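\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\C{\mathbb{C}}
\newcommand\fa{\mathfrak{a}}\newcommand\fb{\mathfrak{b}}
\newcommand\fg{\mathfrak{g}}\newcommand\fh{\mathfrak{h}}
\newcommand\fl{\mathfrak{l}}\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}\newcommand\fs{\mathfrak{s}}
\newcommand\ft{\mathfrak{t}}\newcommand\fu{\mathfrak{u}}
\newcommand\fz{\mathfrak{z}}
\newcommand\fsl{\mathfrak{sl}}\newcommand\fgl{\mathfrak{gl}}
\newcommand\mm{\mathbf{m}}
\newcommand\brho{\bar\rho}
\newcommand\eps{\varepsilon}
\newcommand\DD{\mathcal{D}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\ind{ind}

\title[On Gelfand-Tsetlin filtrations]{On Gelfand-Tsetlin filtrations for Demazure modules of arbitrary level}
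\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B67 (17B56, 05E10)}
\keywords{Current algebra, Demazure module, local Weyl module, Gelfand-Tsetlin filtration, Demazure flag, Nakano positivity}

\begin{document}
\begin{abstract}
The Chari-Loktev basis of a local Weyl module for $\fsl_n[t]$ comes from a Gelfand-Tsetlin filtration, whose quotients are local Weyl modules for $\fsl_{n-1}[t]$. We prove that such filtrations exist for every simple Lie algebra, every Levi subalgebra, and Demazure modules of every level. The quantity that restriction preserves, up to the Dynkin index, is the level plus the dual Coxeter number. Local Weyl modules enter as the case of level zero.

In type $A$ the level thus rises by one from $\fsl_n$ to $\fsl_{n-1}$. We show that the rise is unavoidable when $n\geq4$ and the level is at least two, and we deduce the existence of monomial bases of Gelfand-Tsetlin type at all levels.

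The proof characterizes modules with a Demazure filtration by the curvature of a Hermitian form. It also yields a restriction theorem for all unitary embeddings of symmetrizable Kac-Moody algebras.
\end{abstract}
\maketitle

\section{Introduction}
\noindent
Our subject is the restriction of Demazure modules from one current algebra to a smaller one. Let $\fg=\fu^-\oplus\fh\oplus\fu^+$ be a finite dimensional complex simple Lie algebra, with Chevalley generators $e_i,f_i$ and simple coroots $\alpha_i^\vee$. Its current algebra $\fg[t]=\fg\otimes\C[t]$ is graded by powers of $t$. For a dominant integral weight $\lambda$, the {\em local Weyl module\/} $W(\lambda)$ of \cite{cp,cl} has one generator $u$ and the relations
\begin{equation}\label{e:weyl}
\fu^+[t]\,u=0,\qquad t\fh[t]\,u=0,\qquad hu=\lambda(h)u\ \ (h\in\fh),\qquad f_i^{\lambda(\alpha_i^\vee)+1}u=0 .
\end{equation}
It is finite dimensional. For each integer $\ell\geq1$ it has a quotient $D(\ell,\lambda)$, the {\em Demazure module of level\/} $\ell$, which lies inside an integrable highest weight module of level $\ell$ for the affine algebra. For large $\ell$ this quotient is the irreducible $\fg$-module $V(\lambda)$. We put $D(0,\lambda):=W(\lambda)$. If $\fg$ is simply laced, then $D(0,\lambda)=D(1,\lambda)$ \cite{cl,fl07}.

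For $\fg=\fsl_n$, Chari-Loktev \cite{cl} filter $W(\lambda)$ so that the quotients are local Weyl modules for $\fsl_{n-1}[t]$. They call this a {\em Gelfand-Tsetlin filtration\/}, and obtain their basis by iterating it. The partition overlaid patterns of Raghavan-Ravinder-Viswanath \cite{rrv} record the iteration: the rows of a pattern are the highest weights of the successive quotients, and the overlay accounts for their multiplicities. One would like to have the same structure at higher levels and in other types.

The obvious generalization is false. The module $D(2,4\varpi_2)$ for $\fsl_4[t]$ has no filtration by level two Demazure modules for $\fgl_3[t]$. Our main result, Theorem~\ref{t:main}, is that the generalization becomes true once the level is shifted by the dual Coxeter number $h^\vee$. Let $\fl$ be any Levi subalgebra of $\fg$, and let its simple factors have dual Coxeter numbers $h_k^\vee$ and Dynkin indices $j_k$. {\em For all $\ell\geq0$ and all $\lambda$, the module $D(\ell,\lambda)$ has a filtration by Demazure modules for $\fl[t]$ of any positive levels $m_k$ such that}
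\begin{equation}\label{e:bound}
m_k+h_k^\vee\ \geq\ j_k\,(\ell+h^\vee).
\end{equation}
The bound is independent of $\lambda$. The same shift of level occurs in the coset models of Kazama-Suzuki \cite{ks}.

Three known theorems are special cases. For $\ell=0$ and $\fgl_{n-1}\subset\fsl_n$ the bound is $m\geq1$, and we recover the existence of the Chari-Loktev filtration. For $\ell=0$ and $\fl=\fg$ we recover the level one filtrations of local Weyl modules found by Naoi \cite{naoi}. For $\ell\geq1$ and $\fl=\fg$ simply laced we recover the theorem of Joseph \cite{jos} that the level can be raised; see also Kato \cite{kato}. For proper Levi subalgebras, the closest work known to us besides \cite{cl} is that of Fourier \cite{fou}, which concerns the $\fl[t]$-submodule generated by the highest weight vector of a Weyl module.

In \S\ref{s:typeA} we return to type $A$. There (\ref{e:bound}) reads $m\geq\ell+1$, and we prove that this is best possible for all $n\geq4$ and $\ell\geq2$. Iterating the filtration gives a monomial basis of $D(\ell,\lambda)$ indexed by overlaid patterns in which the level goes up by one from row to row. We do not obtain a closed description of the overlays.

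The proof does not construct the filtration by hand. In \S\ref{s:curv} we show that a module over a Borel subalgebra has a filtration of the required kind exactly when its dual, twisted by $-\rho$, carries Hermitian forms of positive curvature. Positivity survives restriction to a subalgebra, and the change in $\rho$ produces the shift (\ref{e:bound}). The same argument applies to every unitary embedding of symmetrizable Kac-Moody algebras (Theorem~\ref{t:km}), and so to subalgebras other than Levi subalgebras (\S\ref{ss:other}).

Several of the ingredients are borrowed. Ordering weights by length, and detecting filtrations by $\Ext^1$, are ideas of van der Kallen \cite{vdk}; affine versions appear in \cite{ck,kato}. The use of Nakano's identity in the cohomology of loop algebras is due to Teleman \cite{tel}. Our Hermitian forms are defined by the recursion that Kac-Peterson use to prove unitarity \cite[\S11.7]{kac}, and their positivity is suggested by Berndtsson's theorem on direct images \cite{ber}. Section~\ref{s:curv} uses nothing about current algebras or Demazure modules.

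\section{Notation}\label{s:not}
\noindent
We follow \cite{kac}, with two departures: the Cartan subalgebra may be smaller than usual, and weights need not be integral.

\subsection{Kac-Moody algebras}\label{ss:km}
Let $\fn^-\oplus\tilde\ft\oplus\fn$ be a symmetrizable Kac-Moody algebra, with Chevalley generators $e_i,f_i$, simple roots $\alpha_i$ and simple coroots $\alpha_i^\vee$. Let $\ft\subseteq\tilde\ft$ be a subspace defined over $\mathbb R$ that contains the $\alpha_i^\vee$ and a real element $\xi$ with all $\alpha_i(\xi)>0$. We call $\fa=\fn^-\oplus\ft\oplus\fn$ a Kac-Moody algebra too, and say that it is {\em full\/} if $\ft=\tilde\ft$. Put $\fb=\ft\oplus\fn$.

A {\em weight\/} is a real linear form on $\ft$. It is {\em dominant\/} if it is non-negative on the $\alpha_i^\vee$, and {\em integral\/} if it takes integer values on them. Fix a weight $\rho$ with all $\rho(\alpha_i^\vee)=1$. Let $Q$ be the free abelian group on the $\alpha_i$, and $Q_+$ its positive cone; $U(\fn)$ is graded by $Q_+$. Elements of $Q$ give weights, though distinct elements may give the same weight if $\fa$ is not full.

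A {\em symmetrization\/} is a choice of invariant form with all $(\alpha_i|\alpha_i)>0$. It may be scaled independently on the components of the Dynkin diagram. Given one, extend $h_{\alpha_i}=\frac12(\alpha_i|\alpha_i)\alpha_i^\vee$ additively to $h_\beta$, $\beta\in Q$, and put $(\mu|\beta)=\mu(h_\beta)$.

\subsection{Norms}
For a weight $\mu$ and $\beta\in Q$, put
\[ N_\mu(\beta):=2(\mu|\beta)+(\beta|\beta). \]
Let $\Gamma$ be a set of weights stable under adding elements of $Q$. A {\em norm\/} on $\Gamma$ is a real function $\mu\mapsto|\mu|^2$, not necessarily positive, such that $|\mu+\beta|^2-|\mu|^2=N_\mu(\beta)$. If $\fa$ is full, the invariant form gives a norm on the set of all weights.

\subsection{The compact form}
Let $x\mapsto x^\dagger$ be the antilinear anti-involution of $\fa$ that exchanges $e_i$ with $f_i$ and fixes the real elements of $\ft$. The Hermitian form $(x|y^\dagger)$ is positive definite on $\fn$ \cite[Theorem~11.7]{kac}. Choose an orthonormal basis of root vectors $x_a$, with roots $\gamma_a$, in the real form generated by the $e_i$. Then $[x_a,x_b]=\sum_cC_{ab}^cx_c$ with real constants, and invariance of the form gives
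\begin{equation}\label{e:bracket}
[x_a,x_b^\dagger]=\delta_{ab}h_{\gamma_a}+\sum_cC_{cb}^a\,x_c+\sum_cC_{ca}^b\,x_c^\dagger .
\end{equation}
A {\em unitary embedding\/} is a homomorphism $\phi:\fa'\to\fa$ of Kac-Moody algebras that commutes with $\dagger$, maps $\ft'$ into $\ft$, and maps $\fn'$ injectively into $\fn$.

\subsection{Modules and cochains}
By a {\em module\/} we mean a $\fb$-module that is a direct sum of weight spaces, such that for each real $r$ those with $\mu(\xi)\geq r$ span a finite dimensional space. The one dimensional module of weight $\mu$ is $\C_\mu$.

Let $\bigwedge$ be the exterior algebra on symbols $\psi_a$ of degree $\gamma_a\in Q_+$ and weight $-\gamma_a$. We declare its monomials orthonormal, and write $\iota_a$ for the adjoint of multiplication by $\psi_a$. For a module $X$, the cohomology $H^j(\fn,X)$ is that of $\bigwedge^j\otimes X$ with differential
\[ \partial=\partial_0+\sum_a\psi_ax_a,\qquad \partial_0=-\tfrac12\sum_{a,b,c}C_{ab}^c\,\psi_a\psi_b\iota_c . \]
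For a finite dimensional module $M$, put $\Ext^j(M,X):=H^j(\fn,M^*\otimes X)_0$. Then $\Ext^0=\Hom_\fb$, and there are long exact sequences in both variables.

We use Kostant's formula for the Laplacian with trivial coefficients, proved in this generality by Kumar \cite[Theorem~3.4.2]{kum}:
\begin{equation}\label{e:kostant}
\partial_0\partial_0^*+\partial_0^*\partial_0=(\rho|\beta)-\tfrac12(\beta|\beta)\qquad\text{on the part of $\textstyle\bigwedge$ of degree $\beta$.}
\end{equation}
On $\bigwedge^1$ it says
\begin{equation}\label{e:ricci}
\sum_{a,b}C_{ab}^cC_{ab}^{c'}=\delta_{cc'}\,(2\rho-\gamma_c|\gamma_c).
\end{equation}

\subsection{Standard modules}
For a weight $\mu$, let $J_\mu$ be the left ideal of $U(\fn)$ generated by the spaces $U(\fn)_\beta$ with $N_\mu(\beta)>0$. The {\em standard module\/} is $\Delta(\mu):=U(\fn)/J_\mu$, with generator of weight $\mu$. We call $\mu$ {\em admissible\/} if $\Delta(\mu)$ is finite dimensional. In the presence of a norm, $\Delta(\mu)$ is the largest $\fb$-module that is generated by a vector of weight $\mu$ and has no weight of norm exceeding $|\mu|^2$. A {\em standard filtration\/} is a finite filtration whose quotients are standard modules.

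\section{On modules of positive curvature}\label{s:curv}
\noindent
The aim of this section is Theorem~\ref{t:crit}, a criterion for the existence of a standard filtration. Apart from (\ref{e:kostant}), only linear algebra is needed.

A {\em metric\/} on a module $X$ is a positive definite Hermitian form $\langle\ ,\ \rangle$, linear in the first variable, for which the weight spaces are orthogonal. Given a metric, extend the action $\pi$ of $\fb$ to a linear map on $\fa$ by $\pi(x^\dagger):=\pi(x)^*$ for $x\in\fn$. The {\em curvature\/} is the Hermitian form on $\fn^-\otimes X$ that measures how far $\pi$ is from being a representation:
\begin{equation}\label{e:curv}
\Theta\Big(\sum_iy_i^\dagger\otimes u_i\Big):=\sum_{i,j}\Big\langle\big([\pi(y_i),\pi(y_j^\dagger)]-\pi([y_i,y_j^\dagger])\big)u_j,\ u_i\Big\rangle\qquad(y_i\in\fn).
\end{equation}
By (\ref{e:bracket}), for $u=\sum_a x_a^\dagger\otimes u_a$ we have $\Theta(u)=\sum_{a,b}\langle\Theta_{ab}u_b,u_a\rangle$, where
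\begin{equation}\label{e:thetaab}
\Theta_{ab}=[x_a,x_b^*]-\delta_{ab}h_{\gamma_a}-\sum_cC_{cb}^a\,x_c-\sum_cC_{ca}^b\,x_c^* .
\end{equation}
We call $X$ {\em positive\/} if, for every finite dimensional subspace of $\fn^-\otimes X$, some metric on $X$ makes $\Theta$ positive definite on that subspace. This is modelled on Nakano positivity of homogeneous vector bundles on a flag variety. A finite dimensional module $M$ is {\em good\/} if $M^*\otimes\C_{-\rho}$ is positive. By (\ref{e:curv}), neither notion depends on the symmetrization.

Suppose that the weights of $M$ lie in a set with a norm. A weight $\mu$ of $M$ is {\em leading\/} if its norm is the largest possible and, subject to this, $\mu(\xi)$ is the smallest possible. There is then a natural map $\Delta(\mu)\otimes M_\mu\to M$, in which $M_\mu$ serves as a multiplicity space.

\begin{theorem}\label{t:crit}
Let $\Gamma$ be a set of weights with a norm. Let $M$ be a finite dimensional module whose weights are admissible and lie in $\Gamma$. Then $M$ has a standard filtration if and only if it is good. In that case:
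\begin{enumerate}
\item[(A)] for a leading weight $\mu$, the map $\Delta(\mu)\otimes M_\mu\to M$ is injective and its cokernel is good;
\item[(B)] every direct summand of $M$ is good.
\end{enumerate}
\end{theorem}

\noindent
The proof is given in \S\ref{ss:pfcrit}, after three preparatory steps.

\subsection{Formal properties of curvature}
\begin{lemma}\label{l:formal}
\begin{enumerate}
\item The curvature of $\C_{-\sigma}$ is $\sum_a(\sigma|\gamma_a)\|u_a\|^2$. It is non-negative for dominant $\sigma$, and positive definite for $\sigma=\eps\rho$ with $\eps>0$.
\item If $X$ is positive and $Y$ has a metric with $\Theta\geq0$, then $X\otimes Y$ is positive.
\item If $X$ is finite dimensional and positive, so is its pull-back by a unitary embedding.
\item A finite dimensional module filtered by positive modules is positive.
\end{enumerate}
\end{lemma}
\begin{proof}
Item (1) is immediate from (\ref{e:thetaab}). For the product metric on $X\otimes Y$ we have $\Theta_{ab}=\Theta_{ab}^X\otimes1+1\otimes\Theta_{ab}^Y$. Any finite dimensional subspace of $\fn^-\otimes X\otimes Y$ lies in $S\otimes Y$ with $S\subseteq\fn^-\otimes X$ finite dimensional, and (2) follows. By (\ref{e:curv}), the curvature of $\phi^*X$ is the restriction of that of $X$ to $\phi(\fn'^-)\otimes X$, whence (3).

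For (4), split the filtration compatibly with weights: $X=\bigoplus X_i$, with each $X_1\oplus\cdots\oplus X_i$ a submodule. Conjugate the action by the operator that is $s^{-i}$ on $X_i$. This gives isomorphic module structures on $X$, which tend to the direct sum of the quotients as $s\to0$. Let $A\subseteq\fn^-$ be finite dimensional. For the direct sum there is a metric with $\Theta$ positive definite on $A\otimes X$. By continuity the same metric works for small $s$.
\end{proof}

\subsection{A vanishing theorem}
The next result is Nakano's vanishing theorem in degree one (compare \cite{tel}).
\begin{proposition}\label{p:nakano}
If $X$ is positive, then $H^1(\fn,X)_{-2\rho}=0$.
\end{proposition}
\begin{proof}
The families $u=(u_a)$ with $u_a\in X_{\gamma_a-2\rho}$ form a finite dimensional subspace of $\fn^-\otimes X$. Choose a metric with $\Theta$ positive definite on it. For such a family put $T_{ab}:=x_au_b-\sum_cC_{ab}^cu_c$. From (\ref{e:ricci}) and $C_{ba}^c=-C_{ab}^c$ we get
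\[
\sum_{a,b}\langle T_{ab},T_{ba}\rangle=\sum_{a,b}\langle x_au_b,x_bu_a\rangle+2\operatorname{Re}\sum_{a,b,c}C_{ab}^c\langle x_au_b,u_c\rangle+\sum_a(\gamma_a-2\rho|\gamma_a)\|u_a\|^2 .
\]
When $\Theta(u)$ is expanded by (\ref{e:thetaab}), these three terms appear with the opposite sign. Hence
\begin{equation}\label{e:nakano}
\Theta(u)=\Big\|\sum_ax_a^*u_a\Big\|^2-\sum_{a,b}\langle T_{ab},T_{ba}\rangle .
\end{equation}

Let $r_a$ be the height of $\gamma_a$. Represent a class of weight $-2\rho$ by a cocycle $\sum\psi_a\otimes z_a$ that is orthogonal to the coboundaries for the inner product $\sum_ar_a^{-1}\langle z_a,z_a'\rangle$. Put $u_a=z_a/r_a$. Orthogonality means that $\sum_ax_a^*u_a=0$. The cocycle condition is $x_az_b-x_bz_a=\sum_cC_{ab}^cz_c$. Since $r_c=r_a+r_b$ whenever $C_{ab}^c\neq0$, it reads $r_bT_{ab}=r_aT_{ba}$. So each $\langle T_{ab},T_{ba}\rangle$ is non-negative, and (\ref{e:nakano}) gives $\Theta(u)\leq0$. Thus $u=0$.
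\end{proof}

\subsection{A supply of metrics}
Let $I=\bigoplus_{\beta\in Q_+}I_\beta$ be the graded dual of the left $\fn$-module $U(\fn)$, so that $x_aI_\beta\subseteq I_{\beta-\gamma_a}$. Since $U(\fn)$ is free, $H^0(\fn,I)=I_0=\C$ and $H^1(\fn,I)=0$. Fix any weight $\chi$ and put
\[ \kappa_\chi(\beta):=(\chi|\beta)-\tfrac12(\beta|\beta). \]
Define a graded submodule $F=F(\chi)$ of $I$ by induction on height. Put $F_0=I_0$. For $\beta\neq0$, put $F_\beta=\{u\in I_\beta\mid\fn u\subseteq F\}$ if $\kappa_\chi(\beta)>0$, and $F_\beta=0$ otherwise. We make $F$ a module by giving $F_\beta$ the weight $\chi-\rho-\beta$. Its cochains and cohomology are graded by total degree in $Q_+$.

\begin{proposition}\label{p:F}
The module $F(\chi)$ has a metric with $\Theta\geq0$. Its cohomology $H^j(\fn,F(\chi))$ vanishes, for all $j$, in every degree $\beta$ with $\kappa_\chi(\beta)>0$.
\end{proposition}
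\begin{proof}
Write $\kappa=\kappa_\chi$. Take any metric on $F_0$, make the $F_\beta$ orthogonal, and define recursively
\[ \langle u,u'\rangle:=\kappa(\beta)^{-1}\sum_a\langle x_au,x_au'\rangle\qquad(u,u'\in F_\beta\neq0,\ \beta\neq0). \]
This is positive definite because $H^0(\fn,I)=I_0$. By construction $\sum_ax_a^*x_a=\kappa(\beta)$ on $F_\beta$.

We compute $\square=\partial\partial^*+\partial^*\partial$. Braces denote anticommutators. We have
\[ \{\psi_ax_a,\iota_bx_b^*\}=\psi_a\iota_b[x_a,x_b^*]+\delta_{ab}x_a^*x_a,\qquad \{\partial_0,\iota_c\}=-\sum_{a,b}C_{ca}^b\psi_a\iota_b,\qquad\{\partial_0^*,\psi_c\}=-\sum_{a,b}C_{cb}^a\psi_a\iota_b . \]
Comparison with (\ref{e:thetaab}) gives
\[ \square=\{\partial_0,\partial_0^*\}+\sum_ax_a^*x_a+\sum_a\psi_a\iota_ah_{\gamma_a}+R,\qquad\text{where } R:=\sum_{a,b}\psi_a\iota_b\Theta_{ab}. \]
On $\bigwedge_{\beta'}\otimes F_{\beta''}$ the first three terms add up, by (\ref{e:kostant}), to
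\[ (\rho|\beta')-\tfrac12(\beta'|\beta')+\kappa(\beta'')+(\chi-\rho-\beta''|\beta')=\kappa(\beta'+\beta''). \]
So on the finite dimensional space $E^j_\beta$ of $j$-cochains of total degree $\beta$,
\begin{equation}\label{e:box}
\square=\kappa(\beta)+R .
\end{equation}
The operator $R$ is zero on $E^0$, and its form on $E^1=\fn^-\otimes F$ is $\Theta$. For $u\in E^j_\beta$, write $\iota_au=\sum_\omega\omega\otimes u_a^\omega$, where $\omega$ runs over the monomials of $\bigwedge^{j-1}$. Then
\begin{equation}\label{e:R}
\langle Ru,u\rangle=\sum_\omega\Theta(u^\omega),\qquad u^\omega=(u_a^\omega)\in E^1_{\beta-\deg\omega}.
\end{equation}

The spaces $E^1_\beta$ are orthogonal for $\Theta$. We show that $\Theta\geq0$ on $E^1_\beta$ by induction on the height of $\beta$. If $\kappa(\beta)\leq0$, this follows from (\ref{e:box}) and $\square\geq0$. Suppose that $\kappa(\beta)>0$. Then $\square=\kappa(\beta)$ on $E^0_\beta$. By (\ref{e:R}) and the induction hypothesis, $\square\geq\kappa(\beta)$ on $E^2_\beta$. A cocycle in $E^1_\beta$ equals $\partial y$ for some $y\in I_\beta$; then $\fn y\subseteq F$, so $y\in F_\beta$. Hence no non-zero $u\in E^1_\beta$ is killed by both $\partial$ and $\partial^*$. These operators commute with $\square$, so every eigenvalue of $\square$ on $E^1_\beta$ occurs on $E^0_\beta$ or on $E^2_\beta$. Thus $\square\geq\kappa(\beta)$ on $E^1_\beta$, which by (\ref{e:box}) completes the induction.

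Now (\ref{e:box}) and (\ref{e:R}) give $\square\geq\kappa(\beta)$ on every $E^j_\beta$, and the vanishing follows.
\end{proof}

\begin{lemma}\label{l:dual}
Let $\mu$ be admissible. For small $\eps>0$ we have $\Delta(\mu)^*\otimes\C_{-\rho}\cong F(-\mu+\eps\rho)\otimes\C_{-\eps\rho}$. In particular $\Delta(\mu)$ is good.
\end{lemma}
\begin{proof}
The dual $\Delta(\mu)^*$ is the largest graded submodule of $I$ all of whose degrees $\beta$ satisfy $N_\mu(\beta)\leq0$. For $\chi=-\mu+\eps\rho$ we have
\begin{equation}\label{e:kappa}
\kappa_\chi(\beta)=-\tfrac12N_\mu(\beta)+\eps(\rho|\beta).
\end{equation}
Hence $\Delta(\mu)^*\subseteq F(\chi)$. Let $S$ be the finite set of all $\beta+\alpha_i$ with $\beta$ a degree of $\Delta(\mu)^*$. Take $\eps$ so small that on $S$ the inequality $\kappa_\chi>0$ implies $N_\mu\leq0$.

Suppose that the inclusion is proper. Take a homogeneous $u\in F(\chi)$ outside $\Delta(\mu)^*$ whose degree $\beta$ has least height. Then $\fn u\subseteq\Delta(\mu)^*$ and some $e_iu\neq0$. So $\beta\in S$, and $N_\mu(\beta)\leq0$. The submodule $\Delta(\mu)^*+\C u$ contradicts maximality. The last assertion follows from Proposition~\ref{p:F} and Lemma~\ref{l:formal}~(1), (2).
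\end{proof}

\begin{corollary}\label{c:transfer}
Let $\phi:\fa'\to\fa$ be a unitary embedding and $\mu$ an admissible weight of $\fa$. Let $\sigma$ be a weight of $\fa'$ such that $\sigma-(\phi^*\rho-\rho')$ is dominant. Then $\phi^*\Delta(\mu)\otimes\C_\sigma$ is good.
\end{corollary}
\begin{proof}
Its dual, twisted by $-\rho'$, is $\phi^*(\Delta(\mu)^*\otimes\C_{-\rho})\otimes\C_{-(\sigma-\phi^*\rho+\rho')}$. Apply Lemmas~\ref{l:dual} and~\ref{l:formal}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:crit}}\label{ss:pfcrit}
For $\nu\in\Gamma$ put $\nabla(\nu):=F(\nu)\otimes\C_\rho$. Its socle is $\C_\nu$. Since $2\kappa_\nu(\beta)=|\nu|^2-|\nu-\beta|^2$, its other weights have norm less than $|\nu|^2$.

\begin{lemma}\label{l:ext}
Let $\eta,\mu,\nu\in\Gamma$ with $\mu$ admissible, and let $j\geq1$.
\begin{enumerate}
\item $\Ext^j(\C_\eta,\nabla(\nu))=0$ if $|\eta|^2<|\nu|^2$ or $\eta(\xi)\geq\nu(\xi)$.
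\item $\Ext^j(\Delta(\mu),\C_\eta)=0$ if $|\eta|^2\leq|\mu|^2$.
\item $\Ext^j(\Delta(\mu),\nabla(\nu))=0$, and $\Hom(\Delta(\mu),\nabla(\nu))=0$ unless $\mu=\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $j\geq1$ there are no $j$-cochains of degree $\beta=0$. The group in (1) is the part of $H^j(\fn,F(\nu))$ in the degrees $\beta$ with $\nu-\beta=\eta$. In the first case $\kappa_\nu(\beta)>0$ and Proposition~\ref{p:F} applies. In the second case only $\beta=0$ is possible. Similarly, by Lemma~\ref{l:dual}, the group in (2) is the part of $H^j(\fn,F(-\mu+\eps\rho))$ in the degrees with $\mu+\beta=\eta$. It vanishes by (\ref{e:kappa}) and Proposition~\ref{p:F}.

In (3), the cochains of weight zero involve only a finite dimensional submodule of $\nabla(\nu)$. If $|\nu|^2\leq|\mu|^2$, apply (2) to its composition factors. Otherwise apply (1) to those of $\Delta(\mu)$. Finally, the image of a non-zero map $\Delta(\mu)\to\nabla(\nu)$ contains the socle, so $|\nu|^2\leq|\mu|^2$. As $\mu$ is a weight of $\nabla(\nu)$, this forces $\mu=\nu$.
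\end{proof}

Consider the condition
\begin{equation}\label{e:extcond}
\Ext^1(M,\nabla(\nu))=0\qquad\text{for all }\nu\in\Gamma .
\end{equation}
If $M$ has a standard filtration, it is good by Lemmas~\ref{l:dual} and~\ref{l:formal}~(4). If $M$ is good, then $X=M^*\otimes\C_{-\rho}\otimes F(\nu)$ is positive by Proposition~\ref{p:F} and Lemma~\ref{l:formal}~(2). Since $\Ext^1(M,\nabla(\nu))=H^1(\fn,X)_{-2\rho}$, Proposition~\ref{p:nakano} gives (\ref{e:extcond}).

Now assume (\ref{e:extcond}) and $M\neq0$. We produce a standard filtration by induction on $\dim M$. Let $\mu$ be leading, and let $Z$, $L$, $M'$ be the kernel, image and cokernel of $\Delta(\mu)\otimes M_\mu\to M$. For $\nu\neq\mu$ we have $\Hom(L,\nabla(\nu))=0$, so $\Ext^1(M',\nabla(\nu))$ embeds in $\Ext^1(M,\nabla(\nu))=0$. Also $\Ext^1(M',\nabla(\mu))=0$, by Lemma~\ref{l:ext}~(1) and the choice of $\mu$. By induction $M'$ has a standard filtration.

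Therefore $\Ext^2(M',\nabla(\nu))=0$, and so $\Ext^1(L,\nabla(\nu))=0$, for all $\nu$. It follows that every map $Z\to\nabla(\nu)$ extends to $\Delta(\mu)\otimes M_\mu$, and hence is zero if $\nu\neq\mu$. If $Z$ were non-zero it would have a quotient $\C_\nu\subseteq\nabla(\nu)$, with $\nu\neq\mu$ because $Z_\mu=0$. So $Z=0$. This proves the equivalence and (A). Condition (\ref{e:extcond}) passes to direct summands, which proves (B).\hfill$\Box$

\section{Demazure modules and local Weyl modules as standard modules}\label{s:dem}
\noindent
To apply Theorem~\ref{t:crit} we must recognize the standard modules. At integral weights of the Tits cone they are Demazure modules. Local Weyl modules occur at non-integral weights of small positive level.

\subsection{Demazure modules and Demazure functors}\label{ss:functor}
Let $\mu=w\Lambda$, with $\Lambda$ dominant integral and $w$ in the Weyl group. The {\em Demazure module\/} $D_\mu$ is the $\fb$-submodule generated by the extremal vector of weight $\mu$ in the integrable module of highest weight $\Lambda$. If $\fa$ is not full, extend $\mu$ to $\tilde\ft$ first; the choice does not matter.

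Let $\fp_i=\fb\oplus\C f_i$. On finite dimensional modules with integral weights, restriction from $\fp_i$ to $\fb$ has a right adjoint $\ind_i$, given by sections over $\mathbb P^1$, and a left adjoint $\DD_iX=(\ind_iX^*)^*$. Both commute with tensoring by finite dimensional $\fp_i$-modules. We use the following facts; the second is the theorem of Demazure, Kumar and Mathieu \cite[\S\S8.1--8.2]{kum}.
\begin{itemize}
\item $\ind_i\C_\eta$ vanishes if $\eta(\alpha_i^\vee)>0$. Otherwise its weights are $\eta,\eta+\alpha_i,\ldots,s_i\eta$, each occurring once. The weights of $R^1\ind_i\C_\eta$ lie strictly between $\eta$ and $s_i\eta$.
\item $\DD_iD_\mu$ is $D_{s_i\mu}$ if $\mu(\alpha_i^\vee)>0$, and $D_\mu$ otherwise. Moreover $R^1\ind_iD_\mu^*=0$.
\end{itemize}
Consequently $\DD_i$ preserves the class of modules that are filtered by Demazure modules.

\begin{proposition}[cf.\ \cite{vdk}]\label{p:dem}
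For $\mu=w\Lambda$ as above, $\Delta(\mu)=D_\mu$.
\end{proposition}
\begin{proof}
We may assume $\fa$ full. The weights of $D_\mu$ have norm at most $|\mu|^2$ \cite[Proposition~11.4]{kac}, so $\Delta(\mu)$ maps onto $D_\mu$. Let $X$ be a finite dimensional module whose weights lie in $\mu+Q$ and have norm at most $|\mu|^2$. We claim that $\dim\Hom(D_\mu,X)=\dim X_\mu$. This suffices, for then every finite dimensional graded quotient of $\Delta(\mu)$ is a quotient of $D_\mu$.

Induct on the length of $w$. If $\mu$ is dominant, then $D_\mu=\C_\mu$ and $|\mu+\alpha_i|^2>|\mu|^2$ for all $i$, so the claim holds. Otherwise take $i$ with $\mu(\alpha_i^\vee)<0$, and put $Y=\ind_iX$. The norm is strictly convex along $\alpha_i$-strings. So the weights of $Y$ have norm at most $|\mu|^2$. For the same reason, if $\eta$ is a weight of $X$, then $\mu$ is not a weight of $R^1\ind_i\C_\eta$, and it is a weight of $\ind_i\C_\eta$ exactly when $\eta=\mu$. Hence $\dim Y_\mu=\dim X_\mu$. Now
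\[ \Hom_\fb(D_\mu,X)=\Hom_{\fp_i}(D_\mu,Y)=\Hom_\fb(D_{s_i\mu},Y). \]
By induction this space has dimension $\dim Y_{s_i\mu}=\dim Y_\mu$.
\end{proof}

\subsection{Restriction along a unitary embedding}
\begin{theorem}\label{t:km}
Let $\phi:\fa'\to\fa$ be a unitary embedding of full symmetrizable Kac-Moody algebras. Let $\sigma$ be a weight of $\fa'$ such that $\sigma-(\phi^*\rho-\rho')$ is dominant integral. Then, for every Demazure module $D$ of $\fa$, the module $\phi^*D\otimes\C_\sigma$ is filtered by Demazure modules of $\fa'$.
\end{theorem}
\noindent
The case where $\phi$ is the identity is due to Polo and Mathieu \cite{polo,mat} in finite type and to Joseph \cite{jos} in symmetric type; see \cite{kato} for twisted affine algebras. Our concern is with proper subalgebras.
\begin{proof}
The module is good by Proposition~\ref{p:dem} and Corollary~\ref{c:transfer}. By Theorem~\ref{t:crit} and Proposition~\ref{p:dem}, it remains to see that its weights are conjugate to dominant integral weights.

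An integrable highest weight module $V$ of $\fa$ is unitary \cite[Theorem~11.7]{kac}. So the $\fsl_2$ of a positive real root $\beta$ of $\fa'$ acts unitarily on $V$, and its raising operator is locally nilpotent. Hence $V$ is a sum of finite dimensional modules for this $\fsl_2$, and the weights of $\phi^*V$ are integral. Take $V$ of highest weight $\rho$. No non-zero element of $\fn^-$ kills its highest weight vector, so $\phi^*\rho$ is positive on the simple coroots. Thus $\sigma$ is dominant integral.

Now take $V\supseteq D$. As $\phi$ does not decrease heights, a given weight vector is killed by $\phi(\fn'_\beta)$ for all but finitely many $\beta$. So each weight of $\phi^*D\otimes\C_\sigma$ is negative on only finitely many positive real coroots. Reflection in a simple coroot on which it is negative lowers that number, and eventually the weight becomes dominant.
\end{proof}

\subsection{The affine algebra of a semisimple algebra}\label{ss:affine}
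Let $\fs=\fu^-\oplus\fh\oplus\fu^+$ be semisimple, with simple factors $\fs_k$ and longest Weyl group element $w_0$. Put
\[ \hat\fs:=\fs\otimes\C[t,t^{-1}]\oplus\bigoplus_k\C K_k\oplus\C d . \]
There is one canonical central element $K_k$ for each factor, but only one degree operator $d$. This is a Kac-Moody algebra in the sense of \S\ref{ss:km}, with $\fn=\fu^+\oplus t\fs[t]$ and $(x\otimes t^r)^\dagger=x^\dagger\otimes t^{-r}$. It is full when $\fs$ is simple. A graded $\fs[t]$-module is a $\fb$-module on which the $K_k$ act by zero and $d$ acts by the grade.

Weights of $\fs$ are extended by zero on the $K_k$ and $d$. Let $\delta_k$ be the null root of the $k$th factor, and $\Lambda_0^k$ the weight that is $1$ on $K_k$ and zero on $\fh$, $d$ and the other central elements. Let $\brho$ be half the sum of the positive roots of $\fs$. We take
\begin{equation}\label{e:rho}
\rho=\brho+\sum_kh_k^\vee\Lambda_0^k .
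\end{equation}
For a tuple $\mm=(m_k)$ put $\Lambda_\mm=\sum_km_k\Lambda_0^k$. If the $m_k$ are positive integers and $\lambda$ is a dominant integral weight of $\fs$, then
\[ D(\mm,\lambda):=D_{w_0\lambda+\Lambda_\mm}\otimes\C_{-\Lambda_\mm} \]
is a graded $\fs[t]$-module. It is the outer tensor product of the Demazure modules of levels $m_k$ for the factors. For simple $\fs$ we omit the index $k$, and $D(0,\lambda)=W(\lambda)$ as before.

\subsection{Perturbing the weight}
The next proposition allows level zero to be treated along with the positive levels.
\begin{proposition}\label{p:key}
Let $\mm$ consist of positive integers, or let $\fs$ be simple and $\mm=0$. Fix a symmetrization, a dominant integral $\lambda$, and a combination $\Lambda$ of the $\Lambda_0^k$ with positive coefficients. Put $\sigma=\Lambda_\mm+\eps^2\Lambda-\eps\brho$. Then, for all small $\eps>0$,
\[ \Delta(w_0\lambda+\sigma)\cong D(\mm,\lambda)\otimes\C_\sigma . \]
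\end{proposition}
\begin{proof}
Put $\mu_0=w_0\lambda+\Lambda_\mm$ and $\mu=w_0\lambda+\sigma$, so that
\begin{equation}\label{e:pert}
N_\mu(\beta)=N_{\mu_0}(\beta)-2\eps(\brho|\beta)+2\eps^2(\Lambda|\beta).
\end{equation}
Let $v\in D(\mm,\lambda)$ be a non-zero vector of weight $w_0\lambda$. Then $D(\mm,\lambda)=U(\fu^+[t])v$. Let $A$ be the annihilator of $v$ in $U(\fn)$. We must show that $A=J_\mu$.

Only finitely many $\beta\neq0$ have $U(\fn)_\beta v\neq0$. Each is a sum of roots of $\fu^+[t]$, so $(\brho|\beta)>0$. Each also satisfies $N_{\mu_0}(\beta)\leq0$. For $\mm\neq0$ this follows from Proposition~\ref{p:dem}; for $\mm=0$ it holds because the $\fh$-weights of $W(\lambda)$ are weights of $V(\lambda)$. By (\ref{e:pert}), $N_\mu(\beta)<0$ for these $\beta$ when $\eps$ is small. Thus $J_\mu\subseteq A$.

For the other inclusion we find generators of $A$ in degrees where $N_\mu>0$. If $\mm\neq0$, then $A=J_{\mu_0}$. This left ideal has finite codimension in a finitely generated algebra, so finitely many of the $U(\fn)_\beta$ with $N_{\mu_0}(\beta)>0$ generate it. For these, $N_\mu(\beta)>0$ when $\eps$ is small.

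Let $\mm=0$, and put $p_i=-(w_0\lambda)(\alpha_i^\vee)$. Conjugate (\ref{e:weyl}) by $w_0$. This presents $W(\lambda)$ as the module induced from a character of $(\fh\oplus\fu^-)[t]$, modulo the submodule generated by the vectors $e_i^{p_i+1}v$. These are weight vectors killed by $\fu^-$, so they generate that submodule over $U(\fn)$. Hence $A$ is generated by $t\fh[t]$, $t\fu^-[t]$ and the $e_i^{p_i+1}$. For $r\geq1$ and a positive root $\alpha$ of $\fs$, formula (\ref{e:pert}) gives
\[ N_\mu(r\delta)=2r\eps^2(\Lambda|\delta),\qquad N_\mu(r\delta-\alpha)\geq(\alpha|\alpha),\qquad N_\mu\big((p_i+1)\alpha_i\big)=(p_i+1)(1-\eps)(\alpha_i|\alpha_i). \]
All three are positive for $0<\eps<1$.
\end{proof}

\section{Gelfand-Tsetlin filtrations at every level}\label{s:main}
\noindent
We now prove the main theorem, and then extend it beyond Levi subalgebras.

\subsection{Statement}
Let $\fl=\fs\oplus\fz$ be reductive, with centre $\fz$ and semisimple part $\fs=\bigoplus\fs_k\neq0$. A {\em Demazure flag of level\/} $\mm$ of a graded $\fl[t]$-module is a filtration by graded $\fl[t]$-submodules with the following property. Each quotient is a grade shift of some $D(\mm,\nu)$, on which $\fz$ acts by scalars and $t\fz[t]$ by zero.

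Let $\fg$ be simple, with long roots of square length $2$. If $\fl$ is a Levi subalgebra of $\fg$ and $\theta_k$ is the highest root of $\fs_k$, the Dynkin index of $\fs_k$ is $j_k=2/(\theta_k|\theta_k)\in\{1,2,3\}$.

\begin{theorem}\label{t:main}
Let $\fg$ be a simple Lie algebra, $\fl$ a Levi subalgebra, and $\ell\geq0$ an integer. Let $m_k$ be positive integers with
\[ m_k+h_k^\vee\geq j_k(\ell+h^\vee)\qquad\text{for all }k. \]
Then, for every dominant integral $\lambda$, the restriction of $D(\ell,\lambda)$ to $\fl[t]$ has a Demazure flag of level $\mm$.
\end{theorem}

\subsection{From standard filtrations to flags}
For $\eps\geq0$, define a weight of $\hat\fs$ by
\[ \sigma_\eps:=(1+3\eps^2)\Lambda_\mm-\eps\brho . \]
\begin{lemma}\label{l:flag}
Let $M$ be a finite dimensional graded $\fl[t]$-module on which $\fz$ acts semisimply, and let the $m_k$ be positive integers. Suppose that $M\otimes\C_{\sigma_\eps}$ is good for $\hat\fs$, either for $\eps=0$ or for all small $\eps>0$. Then $M$ has a Demazure flag of level $\mm$.
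\end{lemma}
\begin{proof}
Choose the symmetrization in which the long roots of the $k$th factor have square length $2/m_k$. Then $h_{\delta_k}=K_k/m_k$. Put $c=1+3\eps^2$, and let $\Gamma$ be the set of weights with $\mu(K_k)=cm_k$ for all $k$. For $\mu\in\Gamma$ we have $(\mu|\delta_k)=c$ for every $k$. So, with a bar for restriction to $\fh$,
\[ |\mu|^2:=(\bar\mu|\bar\mu)+2c\,\mu(d) \]
is a norm on $\Gamma$. An element of $Q_+$ has the form $\beta=\bar\beta+\sum n_k\delta_k$ with $n_k\geq0$, and only finitely many of these satisfy $|\mu+\beta|^2\leq|\mu|^2$. Thus all of $\Gamma$ is admissible, and Theorem~\ref{t:crit} applies.

In the second case of the hypothesis, take $\eps$ so small that Proposition~\ref{p:key} holds for each of the finitely many dominant $\fh$-weights of $M$. In the first case use Proposition~\ref{p:dem}. Either way, if $\nu$ is a weight of $M$ with $\bar\nu$ antidominant, then $\Delta(\nu+\sigma_\eps)$ is a grade shift of $D(\mm,w_0\bar\nu)\otimes\C_{\sigma_\eps}$.

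Let $M'\neq0$ be a graded $\fl[t]$-quotient of $M$ with $M'\otimes\C_{\sigma_\eps}$ good. Let $\mu=\nu+\sigma_\eps$ be a leading weight of the latter. For a simple root $\alpha_i$ of $\fs$ and $p=\nu(\alpha_i^\vee)$,
\[ N_\mu(-r\alpha_i)=r(r-p+\eps)(\alpha_i|\alpha_i). \]
If $p>0$, then $\mu-p\alpha_i$ is a weight whose norm is at least $|\mu|^2$ and whose value on $\xi$ is smaller. This is impossible, so $p\leq0$. Taking $r=1$ now shows that $f_iM'_\nu=0$. Also $t\fz[t]M'_\nu=0$, since $t\fz[t]$ preserves $\fh$-weights and raises the grade.

It follows that $L:=U(\fn)M'_\nu$ is an $\fl[t]$-submodule killed by $t\fz[t]$. By Theorem~\ref{t:crit}~(A), up to a grade shift,
\begin{equation}\label{e:layer}
L\cong D(\mm,w_0\bar\nu)\otimes M'_\nu
\end{equation}
as $\fb$-modules. A map of finite dimensional $\fs$-modules that commutes with $\fh\oplus\fu^+$ commutes with $\fs$, so (\ref{e:layer}) holds over $\fs[t]$. The centre $\fz$ acts through $M'_\nu$, where it is diagonalizable. Thus $L$ is a direct sum of modules of the kind allowed in a flag. By Theorem~\ref{t:crit}~(A) again, $(M'/L)\otimes\C_{\sigma_\eps}$ is good. Start with $M'=M$ and repeat.
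\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
After conjugation, $\fs$ is generated by some of the pairs $e_i,f_i$. The inclusion extends to a unitary embedding $\phi:\hat\fs\to\hat\fg$ with $K_k\mapsto j_kK$ and $d\mapsto d$. Mark with a prime the weights $\rho$ and $\brho$ of $\hat\fs$. The simple coroots of $\fs$ are simple coroots of $\fg$, so $\phi^*\brho=\brho'$. With (\ref{e:rho}) we get
\[ \phi^*\Lambda_0=\sum_kj_k\Lambda_0^k,\qquad\phi^*\rho-\rho'=\sum_k(j_kh^\vee-h_k^\vee)\Lambda_0^k . \]
Put $\zeta=(\ell+\eps^2)\Lambda_0-\eps\brho$. By Proposition~\ref{p:key}, for all small $\eps>0$ the module $D(\ell,\lambda)\otimes\C_\zeta$ is a finite dimensional standard module for $\hat\fg$. The weight
\[ (\sigma_\eps-\phi^*\zeta)-(\phi^*\rho-\rho')=\sum_k\Big(m_k+h_k^\vee-j_k(\ell+h^\vee)+\eps^2(3m_k-j_k)\Big)\Lambda_0^k \]
is dominant. So $D(\ell,\lambda)\otimes\C_{\sigma_\eps}$ is good for $\hat\fs$, by Corollary~\ref{c:transfer}. Lemma~\ref{l:flag} gives the flag.\hfill$\Box$

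\subsection{Other subalgebras}\label{ss:other}
Let $\fs$ be any simple subalgebra of $\fg$, with Dynkin index $j$, dual Coxeter number $h_\fs^\vee$ and highest root $\theta$. A compact form of $\fs$ lies in one of $\fg$. So after conjugation $\fs$ is stable under $\dagger$, and has Cartan and Borel subalgebras inside those of $\fg$. Then $\hat\fs\to\hat\fg$ is a unitary embedding. The proof of Theorem~\ref{t:km} shows that $\tau:=\phi^*\brho-\brho'$ is a dominant integral weight of $\fs$.

\begin{corollary}\label{c:other}
Let $\ell,\ell'\geq1$, and let $\lambda,\lambda'$ be dominant integral weights of $\fg$.
\begin{enumerate}
\item As an $\fs[t]$-module, $D(\ell,\lambda)$ has a Demazure flag of every level $m\geq j(\ell+h^\vee)-h_\fs^\vee+\tau(\theta^\vee)$.
\item As a $\fg[t]$-module, $D(\ell,\lambda)\otimes D(\ell',\lambda')$ has a Demazure flag of every level $m\geq\ell+\ell'+2h^\vee-1$.
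\end{enumerate}
\end{corollary}
\begin{proof}
In this proof, ``filtered'' means filtered by Demazure modules over $\fb$. For (1), put $M=D(\ell,\lambda)$ and $m_0=j(\ell+h^\vee)-h_\fs^\vee$. By Theorem~\ref{t:km}, $M\otimes\C_{\tau+m_0\Lambda_0}$ is filtered. Let $\DD$ be the composite of the $\DD_i$ along a reduced word for $w_0$. Applying $\DD$ shows that $M\otimes V(\tau)\otimes\C_{m_0\Lambda_0}$ is filtered. The weight $-w_0\tau+(m-m_0)\Lambda_0$ is dominant integral, so twisting by it keeps the module filtered (Theorem~\ref{t:km} for the identity). Applying $\DD$ again shows that $M\otimes V(\tau)\otimes V(\tau)^*\otimes\C_{m\Lambda_0}$ is filtered. Its direct summand $M\otimes\C_{m\Lambda_0}$ is good by Theorem~\ref{t:crit}, and Lemma~\ref{l:flag} applies with $\eps=0$.

For (2), run the same argument for the diagonal embedding $\hat\fg\to\hat\fg\oplus\hat\fg$. Here $\phi^*\rho-\rho'=\brho+h^\vee\Lambda_0$. So $m_0=\ell+\ell'+h^\vee$, $\tau=\brho$ and $\tau(\theta^\vee)=h^\vee-1$.
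\end{proof}
\noindent
For $\fsl_2$, flags of the smaller level $\ell+\ell'$ are studied in \cite{sk}. We do not claim that the bounds in the corollary are optimal.

\section{The chain of general linear algebras}\label{s:typeA}
\noindent
We show that the level given by Theorem~\ref{t:main} for $\fgl_{n-1}\subset\fgl_n$ cannot be lowered, and then iterate the filtration to get bases.

\subsection{Conventions}
For a non-increasing sequence $\lambda\in\mathbb Z^n$ with sum $|\lambda|$, let $D_n(\ell,\lambda)$ be the corresponding module for $\fsl_n[t]$. Extend it to $\fgl_n[t]$ so that the identity matrix acts by $|\lambda|$ and its multiples by positive powers of $t$ act by zero. For $n=1$ the module is one dimensional.

By Theorem~\ref{t:main}, $D_n(\ell,\lambda)$ has a flag whose quotients are grade shifts of modules $D_{n-1}(\ell+1,\nu)$; for $n=2$ this is trivial. Let $P^\ell_{\lambda\nu}(q)\in\mathbb Z_{\geq0}[q]$ count the quotients of highest weight $\nu$ by their grade. It does not depend on the flag, because the graded characters of the $D_{n-1}(\ell+1,\nu)$ are unitriangular in the irreducible characters.

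When $\ell=0$ the quotients $D_{n-1}(1,\nu)$ are again local Weyl modules, so the level can be reset to zero after every step. This is the situation of \cite{cl,rrv}. It does not persist at higher levels.

\subsection{The level must rise}
\begin{theorem}\label{t:sharp}
Let $n\geq4$, $\ell\geq2$ and $m\geq1$. The modules $D_n(\ell,\lambda)$ all have Demazure flags of level $m$ over $\fgl_{n-1}[t]$ if and only if $m\geq\ell+1$.
\end{theorem}
\begin{proof}
Sufficiency is Theorem~\ref{t:main}. By the case $\fl=\fg$ of that theorem, a flag of level $m\leq\ell$ refines to one of level $\ell$. So it is enough to show that $D=D_n(\ell,2\ell\varpi_2)$ has no flag of level $\ell$. Suppose that it has one.

By \cite[Theorems~1 and~2]{fl06}, in type $A$ the module $D(\ell,\ell\varpi_i+\ell\varpi_j)$ is isomorphic to $V(\ell\varpi_i)\otimes V(\ell\varpi_j)$ over the finite dimensional algebra. Let $M\subseteq D$ be the subspace on which the matrix unit $E_{nn}$ acts by $\ell$. It inherits a flag of level $\ell$. By the classical branching rule, as a $\fgl_{n-1}$-module,
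\[ M\cong\bigoplus_{a=0}^\ell V(\ell,a,0,\ldots)\otimes V(\ell,\ell-a,0,\ldots). \]
All its weights are at most $\nu=(2\ell,\ell,0,\ldots)$. By \cite{prv}, the multiplicity of $V(\eta+\eta'-\beta)$ in $V(\eta)\otimes V(\eta')$ is the dimension of the weight $-\beta$ part of
\[ U(\fu^-)\Big/\sum_i\Big(U(\fu^-)f_i^{\eta(\alpha_i^\vee)+1}+f_i^{\eta'(\alpha_i^\vee)+1}U(\fu^-)\Big). \]
This gives the following multiplicities. The four weights are dominant because $\ell\geq2$.
\[
\begin{array}{l|cccc}
&\nu&\nu-\alpha_1&\nu-\alpha_2&\nu-\alpha_1-\alpha_2\\ \hline
\text{summand with }a=0\text{ or }a=\ell&1&0&0&1\\
\text{summand with }0<a<\ell&1&1&1&2\\ \hline
M&\ell+1&\ell-1&\ell-1&2\ell
\end{array}
\]
The first row also describes $D_{n-1}(\ell,\nu)$, since $\nu=\ell\varpi_1+\ell\varpi_2$. So the flag of $M$ has $\ell+1$ quotients of highest weight $\nu$, and $\ell-1$ of each of the highest weights $\nu-\alpha_1$ and $\nu-\alpha_2$.

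Let $\{i,j\}=\{1,2\}$, and let $u$ be the highest weight generator of $D_{n-1}(\ell,\nu-\alpha_i)$. We have $(\nu-\alpha_i)(\alpha_j^\vee)=\ell+1$. So, in the ambient integrable module, $u$ has weight $-1$ for the coroot $K-\alpha_j^\vee$ of $f_j\otimes t$. Hence $(f_j\otimes t)u\neq0$. This vector is killed by $\fu^+$, because $t\fh[t]u=0$. Thus each of the quotients counted above contains $V(\nu-\alpha_1-\alpha_2)$. We get $2\ell\geq(\ell+1)+2(\ell-1)$, which contradicts $\ell\geq2$.
\end{proof}

\subsection{Overlaid patterns and bases}
Fix an order on the elements $E_{ij}\otimes t^r$ with $i>j$. A {\em monomial\/} is an ordered product of these. By a {\em pattern bounded by\/} $\lambda\in\mathbb Z^n$ we now mean a list $\lambda^1,\ldots,\lambda^n=\lambda$ of non-increasing sequences $\lambda^k\in\mathbb Z^k$. The rows need not interlace.

\begin{corollary}\label{c:basis}
For all $\ell\geq0$, $k\geq2$, and non-increasing $\lambda\in\mathbb Z^k$, $\nu\in\mathbb Z^{k-1}$, there is a set $\mathcal O_\ell(\lambda,\nu)$ of monomials in $U(\fgl_k[t])$, counted by grade by $P^\ell_{\lambda\nu}(q)$, such that the following holds. For every $n$, $\ell$ and $\lambda$, with $u$ the highest weight generator of $D_n(\ell,\lambda)$, the vectors
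\[ y_2\,y_3\cdots y_n\,u,\qquad y_k\in\mathcal O_{\ell+n-k}(\lambda^k,\lambda^{k-1}), \]
taken over all patterns bounded by $\lambda$, form a basis of $D_n(\ell,\lambda)$. In particular its graded character is
\[ \sum_{\lambda^1,\ldots,\lambda^n=\lambda}\ z_1^{|\lambda^1|}\prod_{k=2}^nP^{\,\ell+n-k}_{\lambda^k\lambda^{k-1}}(q)\;z_k^{|\lambda^k|-|\lambda^{k-1}|}. \]
\end{corollary}
\begin{proof}
For $k=2$, choose any monomials whose values on $u$ form a basis, and sort them by weight. For $k\geq3$, consider a step $L\subseteq M'$ in the proof of Lemma~\ref{l:flag} for $M=D_k(\ell,\lambda)$. The submodule $L$ contains the whole weight space $M'_\nu$. It therefore contains the whole weight space conjugate to it under $w_0$, and by (\ref{e:layer}) this is its space of highest weight generators. That weight space of $M'$ is spanned by the images of vectors $yu$ with $y$ a monomial. Select a basis from among them. Each selected vector generates a shifted Demazure module of level $\ell+1$ for $\fgl_{k-1}[t]$, and $L$ is the direct sum of these. Collect the selected monomials over all steps and sort them by weight to define the sets $\mathcal O_\ell$. The assertions follow by induction on $n$.
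\end{proof}

For local Weyl modules, \cite{cl,rrv} describe the overlays as partitions that fit into rectangles. At higher levels the overlays above are found by selection. A combinatorial description of them, and with it a manifestly positive formula for $P^\ell_{\lambda\nu}(q)$, remains to be found.

\end{document}
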